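# Quantum variance on GL(3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with a power saving, for the quantum variance of families of Hecke–Maass cusp forms on congruence covers of $\mathrm{SL}_3(\mathbb Z)\backslash \mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$. The limit is an inner product of theta lifts to $G_2$. Earlier formulas of this kind for cusp forms were confined to forms of $\mathrm{GL}_2$. The proof uses the minimal representation of $E_6$.

## 1. Introduction

### 1.1. Overview

Let $\mathbf Y$ be a locally symmetric space of finite volume, and let $\mathcal F$ be a large family of $L^2$-normalized eigenfunctions on $\mathbf Y$ or its finite covers. Each $\varphi\in\mathcal F$ defines a probability measure $\mu_\varphi(\Psi)=\int\Psi|\varphi|^2$ on $\mathbf Y$. Quantum ergodicity says that most of these measures are nearly uniform. The *quantum variance problem* asks for the leading asymptotics of
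$$\sum_{\varphi\in\mathcal F}\mu_\varphi(\Psi_1)\overline{\mu_\varphi(\Psi_2)}$$
for fixed $\Psi_1,\Psi_2$ of mean zero. In negative curvature, semiclassical methods save a logarithm over the trivial bound [Ze], whereas the expected saving is a power [FP].

For Hecke eigenforms on the modular surface, Luo and Sarnak obtained an essentially sharp bound [LS1]. The asymptotics were then found by Luo–Sarnak [LS2], Zhao [Zh] and Sarnak–Zhao [SZ]. Nelson treated quotients attached to quaternion algebras, first in the depth aspect [N1] and later in the eigenvalue aspect [N2].

Much less is known in higher rank. There are equidistribution theorems, such as [SV] and [BM], and the variance of degenerate Eisenstein series was studied in [CDK]. For cusp forms on a simple group of rank at least two, we know of no earlier asymptotic formula, nor of an upper bound of the expected order. One obstacle is that invariant trilinear forms on generic representations of $\mathrm{GL}_3$ are not unique, so no triple product formula expresses $\mu_\varphi(\Psi)$ through $L$-values.

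This article solves the problem for $\mathrm{GL}_3$ in the depth aspect.

### 1.2. Statement of main result

Set $G:=\mathrm{PGL}_3$ and $\mathbf Y:=\mathrm{SL}_3(\mathbb Z)\backslash \mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$. Fix a prime $p\equiv2\pmod 3$, for instance $p=2$, and let $N\to\infty$.

Let $\mathcal F_N$ be the set of cuspidal automorphic representations $\pi$ of $G(\mathbb A)$ that are spherical at every place other than $p$, and for which $\pi_p$ is a supercuspidal representation of depth $N$ attached to the unramified cubic extension. (The precise definition is in §2.2.) Each $\pi\in\mathcal F_N$ contains a distinguished irreducible representation of $G(\mathbb Z_p)$, consisting of Hecke–Maass cusp forms of level $p^{N+1}$. All unit vectors $\varphi$ in it give the same measure $\mu_\varphi$ on $\mathbf Y$, which we denote by $\mu_\pi$.

Fix a bi-$\mathrm{SO}(3)$-invariant function $f_\infty\in C_c^\infty(G(\mathbb R))$, and let $h(\pi)$ be its eigenvalue on the spherical vector of $\pi_\infty$. Let $\iota_\pi:=\operatorname{res}_{s=1}L^{(p)}(s,\pi\times\tilde\pi)$ be the usual harmonic weight. Put
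$$V_N(\Psi_1,\Psi_2):=p^{-2N}\sum_{\pi\in\mathcal F_N}\iota_\pi\,|h(\pi)|^2\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}.$$

**Theorem 1.** *Let $\Psi_1,\Psi_2$ be Hecke–Maass cusp forms on $\mathbf Y$.*

1. ***Convergence.*** *There are $\delta>0$ and a number $V_\infty(\Psi_1,\Psi_2)$ such that*
$$V_N(\Psi_1,\Psi_2)=V_\infty(\Psi_1,\Psi_2)+O(p^{-\delta N}).$$
*The implied constant depends on $p,f_\infty,\Psi_1,\Psi_2$.*

2. ***The limit.*** *We have*
$$V_\infty(\Psi_1,\Psi_2)=C\,\langle\theta(\Psi_1),\theta(\Psi_2)\rangle,$$
*where $\theta(\Psi_i)$ is the cusp form on $G_2$ defined in §3 and $C>0$ does not depend on the $\Psi_i$. The limit vanishes unless $\Psi_2$ is proportional to $\Psi_1$ or to $\overline{\Psi_1}$.*

3. ***Nonvanishing.*** *For each nonzero Hecke–Maass cusp form $\Psi$ on $\mathbf Y$, there is a choice of $f_\infty$ for which $V_\infty(\Psi,\Psi)>0$.*

The case $\overline{\Psi_1}$ in part 2 is necessary. Each $\mu_\pi$ is invariant under $g\mapsto{}^tg^{-1}$, and this involution carries $\Psi_1$ to a multiple of $\overline{\Psi_1}$.

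### 1.3. Application to quantum unique ergodicity

The local components allowed at $p$ have total Plancherel measure $\asymp p^{5N}$, which is therefore the natural size of the family. The trivial bound for the sum in $V_N$ is of this order. Theorem 1 shows that its true order is $p^{2N}$, corresponding to fluctuations $\mu_\pi(\Psi)$ of mean square $p^{-3N}$. In particular, Chebyshev's inequality gives, for every $\eta\ge0$,
$$\sum_{\pi\in\mathcal F_N:\ |\mu_\pi(\Psi)|>p^{-\eta N}}\iota_\pi|h(\pi)|^2\ll p^{(2+2\eta)N}.$$

### 1.4. Method

We write the variance, by Parseval and a seesaw, as the squared norm of a restricted theta kernel, and evaluate that norm by equidistribution. This technique is due to Nelson [N1], who carried it out for quaternion algebras with the Weil representation. Here we use the following seesaw inside $E_6$:
$$\begin{matrix}G_2&&(\mathrm{SL}_3\times \mathrm{SL}_3)/\mu_3\\ |&\times&|\\ \mathrm{SL}_3&&\mathrm{PGL}_3.\end{matrix}$$
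Its local theory has recently been studied by Bakić, Gan and Savin [BGS]. The global lift from $\mathrm{PGL}_3$ to $G_2$ is that of [GRS2] and [GS].

The main point is that a single vector in the minimal representation serves for every $N$. We show that $V_N$ is exactly the integral of the fixed function $\theta(\Psi_1)\overline{\theta(\Psi_2)}$ over a translate of a closed $\mathrm{SL}_3$-orbit in the adelic quotient of $G_2$. These translates equidistribute.

## 2. Preliminaries

### 2.1. Generalities

Write $q:=p^N$ and $S:=\{\infty,p\}$. The letter $\ell$ denotes a prime other than $p$. Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$. For a semisimple or unipotent group $R$, or a semidirect product of such groups, give $[R]:=R(\mathbb Q)\backslash R(\mathbb A)$ the invariant probability measure. The groups $K_\ell:=G(\mathbb Z_\ell)$ and $K_p:=G(\mathbb Z_p)$ have volume one. Functions on $\mathbf Y$ are regarded as functions on $[G]$.

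Let $U_2$ be the upper unipotent subgroup of $\mathrm{GL}_2$, and let $E_{ij}$ be the matrix units. The constants $C_1,C_2,\dots$ are positive and independent of $N$, $f_\infty$ and the $\Psi_i$.

### 2.2. Families of supercuspidal type

Let $\mathcal E$ be the set of trace zero matrices in $M_3(\mathbb F_p)$ with irreducible characteristic polynomial. Let $K_p(N)$ be the image of $1+qM_3(\mathbb Z_p)$ in $K_p$. Each $\xi\in\mathcal E$ defines a character
$$\psi_\xi(1+qx):=\psi_p(\operatorname{tr}(\xi x)/p)$$
of $K_p(N)$. The condition at $p$ in the definition of $\mathcal F_N$ is that $\pi_p$ contain some $\psi_\xi$.

By Carayol [Ca], an irreducible representation of $G(\mathbb Q_p)$ containing some $\psi_\xi$ is supercuspidal. It is compactly induced from an irreducible representation $\tau$ of $K_p$ of dimension
$$d_N=q^3(p-1)(p^2-1),$$
and $\tau$ is the sum of the $\psi_\xi$-eigenspaces for $\xi\in\mathcal E$. This is the distinguished representation of §1.2. Schur's lemma shows that $\mu_\pi$ is well defined.

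Define a function on $M_3(\mathbb Q_p)$ by
$$\sigma(x):=1_{M_3(\mathbb Z_p)}(x)\sum_{\xi\in\mathcal E}\psi_p(\operatorname{tr}(\xi x)/p).$$
It is invariant under conjugation by $K_p$, multiplication by $\mathbb Z_p^\times$, and translation by $\mathbb Z_p+pM_3(\mathbb Z_p)$. Let $f_N$ be the function on $G(\mathbb Q_p)$ supported on $K_p(N)$ and given there by
$$f_N(1+qx)=\kappa q^8\sigma(x),\qquad \kappa:=p^{-8}|G(\mathbb F_p)|.$$
It acts as the projection onto $\tau$ in the representations above, and as zero in all other irreducible representations.

**Lemma 2.** *We have $\sigma(E_{12}+E_{23})>0$.*

*Proof.* The sum is $\sum_{\xi\in\mathcal E}\psi_p((\xi_{21}+\xi_{32})/p)$. Conjugation by $1+tE_{12}$ fixes $\xi_{21},\xi_{31}$ and replaces $\xi_{32}$ by $\xi_{32}-t\xi_{31}$. So the terms with $\xi_{31}\ne0$ cancel. If $\xi_{31}=0$, irreducibility forces $\xi_{21}\xi_{32}\neq0$. Conjugating by diagonal matrices, we find that the sum is $(-1)^2$ times the number of $\xi\in\mathcal E$ with $\xi_{31}=0$ and $\xi_{21}=\xi_{32}=1$. Companion matrices are of this form. ∎

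### 2.3. Harmonic weights

For $\pi\in\mathcal F_N$ and $w\in\mathrm{GL}_2(\mathbb Q_\ell)$, let $W_{\pi,\ell}(w)$ be the value at $\operatorname{diag}(w,1)$ of the normalized spherical Whittaker function of $\pi_\ell$. By Rankin–Selberg theory [JS], for $s>0$,
$$\prod_\ell\int_{U_2\backslash \mathrm{GL}_2(\mathbb Q_\ell)}W_{\pi,\ell}\overline{W_{\pi',\ell}}\,|\det|^s=\frac{L^{(p)}(1+s,\pi\times\tilde\pi')}{\zeta^{(p)}(3+3s)}.\tag{2.1}$$
As $s\to0$, the quantity $sL^{(p)}(1+s,\pi\times\tilde\pi')$ tends to $\iota_\pi$ if $\pi=\pi'$, and to zero otherwise.

Let $\mathfrak c(\pi)$ be the analytic conductor. The convexity bound (see [Li]) gives
$$sL^{(p)}(1+s,\pi\times\tilde\pi)\ll\mathfrak c(\pi)^{O(1)}\qquad(0<s\le1).\tag{2.2}$$
Since $f_\infty$ is smooth, $\sum_{\pi\in\mathcal F_N}|h(\pi)|\mathfrak c(\pi)^B$ converges for every $B$ and $N$.

### 2.4. Subgroups of $E_6$

We use the standard model for $E_6$; see [MS], [BGS]. Let $H$ be the split adjoint group of type $E_6$, with its Chevalley integral structure. Put $J:=M_3$, identify $J$ with its dual by the trace form, and write $x^\#$ for the adjugate of $x\in J$. Let $V$ have basis $e_1,e_2,e_3$ and dual basis $e_i^*$. Then
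$$\operatorname{Lie}H=\mathfrak{sl}(V)\oplus(\mathfrak{sl}_3\oplus\mathfrak{sl}_3)\oplus(V\otimes J)\oplus(V^*\otimes J).$$
The group $G$ embeds in $H$, acting on $J$ by conjugation and trivially on $V$. Its centralizer is $G_2$, with Lie algebra $\mathfrak{sl}(V)\oplus(V\otimes1)\oplus(V^*\otimes1)$. Set
$$L:=\mathrm{SL}(V)\subset G_2,\qquad L_0:=\{\operatorname{diag}(y_0,\det y_0^{-1}):y_0\in\mathrm{GL}_2\}\subset L,$$
$$n(x):=\exp(e_2\otimes x),\qquad\alpha(z):=\operatorname{diag}(z^{-2},z,z)\in L_0.$$
The map $n$ is a homomorphism on $J$, and it takes scalars into $G_2$. Its image commutes with $E_{21},E_{13},E_{23}$. For $t=\operatorname{diag}(t_1,t_2,t_3)\in L$ and $g\in G$, we have $tn(x)t^{-1}=n(t_2x)$ and $g^{-1}n(x)g=n(g^{-1}xg)$.

The cocharacter $\operatorname{diag}(z,1,z^{-1})$ of $L$ defines the Heisenberg parabolic $MU$ of $H$. The Levi factor $M$ contains $G$, $n(J)$ and the diagonal torus of $L$. The center of $U$ is the root group of $E_{13}$. The group $M$ acts on it by a character $\omega$, with $\omega(t)=t_1/t_3$. The abelianization of $U$ is
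$$\langle E_{23}\rangle\oplus(e_3^*\otimes J)\oplus(e_1\otimes J)\oplus\langle E_{12}\rangle.$$
Using $\psi$, we identify characters of $[U]$ with quadruples in $\mathbb Q\times J(\mathbb Q)\times J(\mathbb Q)\times\mathbb Q$, in this order. Put $\chi_0:=(1,0,0,0)$ and $\chi^m(u):=\chi(mum^{-1})$. With suitable signs in the identifications,
$$\chi_0^{n(x)t}=\Big(\frac{t_2}{t_3},\ \frac{x}{t_3},\ t_1x^\#,\ \frac{t_1}{t_2}\det x\Big).\tag{2.3}$$

The cocharacter $\operatorname{diag}(z,z,z^{-2})$ defines a second parabolic $Q$ of $H$. It contains $G$, $L_0$ and $n(J)$. It normalizes the abelian subgroups
$$Z:=\exp\langle E_{13},E_{23}\rangle\subset L,\qquad A:=Z\exp(e_3^*\otimes J)\subset U.$$

### 2.5. The minimal representation

Let $\Pi=\otimes\Pi_v$ be the minimal automorphic representation of $H(\mathbb A)$ [GRS1], [GS]. It is spherical at every prime. We work with its smooth vectors $\phi$, which are realized as functions $\Theta_\phi$ of uniform moderate growth. Put
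$$\mathcal W_\phi(y):=\int_{[U]}\Theta_\phi(uy)\overline{\chi_0(u)}\,du.$$
We use the following published facts.

**(M1)** A character of $[U]$ with first entry $1$ occurs in $\Theta_\phi$ only if it is $\chi_0^{n(x)}$ for some $x\in J(\mathbb Q)$ [MS, §6].

**(M2)** At each prime, the space of $(U,\chi_0)$-equivariant functionals on $\Pi_v$ is one-dimensional. The stabilizer of $\chi_0$ in $M$ acts on it by $|\omega|^2$ [MS, §6].

**(M3)** This functional is nonzero on the spherical vector. The resulting function $\mathcal W_\ell$, normalized by $\mathcal W_\ell(1)=1$, satisfies
$$\mathcal W_\ell(m)=|\omega(m)|^2(1+\ell+\dots+\ell^k)\qquad(m\in M(\mathbb Q_\ell)).$$
Here $k$ is the least valuation of a coordinate of $\chi_0^m$, and the sum is zero if $k<0$ [KP, Theorem 1.1.3].

**(M4)** On vectors of $\Pi_\ell$ that are spherical for $G\times G_2$, the two Hecke algebras match according to the embedding $\mathrm{SL}_3(\mathbb C)\subset G_2(\mathbb C)$ [SW, Theorem 1.1].

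**(M5)** If $\Psi$ is a cusp form on $[G]$, then $y\mapsto\int_{[G]}\Psi(g)\Theta_\phi(gy)\,dg$ is cuspidal on $[G_2]$ [GS, Theorem 5.1]. It is therefore bounded, together with its derivatives.

We record three consequences. First, (M2) gives
$$\mathcal W_\phi(g\,\alpha(z)\,y)=|z|^{-6}\mathcal W_\phi(y)\qquad(g\in G(\mathbb A),\ z\in\mathbb A^\times).\tag{2.4}$$
At the real place this follows from the finite places, by rational invariance and the density of rational points. Second, if $\phi$ is spherical outside $S$, then $\mathcal W_\phi(y)=\mathcal W_\phi(y_S)\prod_\ell\mathcal W_\ell(y_\ell)$. Third, by (M1), the Fourier coefficient of $\Theta_\phi$ along $[Z]$ with frequencies $(0,1)$ on $(E_{13},E_{23})$ is
$$\sum_{x\in J(\mathbb Q)}\mathcal W_\phi(n(x)y).\tag{2.5}$$

The group $L_0(\mathbb Q)$ permutes the nontrivial characters of $[Z]$ transitively, and $Z(\mathbb A)$ acts nontrivially on $\Pi$. Hence $\mathcal W_\phi\ne0$ for some $\phi$. By (M2) and (M3), we may take this $\phi$ spherical outside $S$.

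## 3. Definition of a theta lift

Put $r(u,c):=\operatorname{diag}(u^{-1},u,1)(1+cE_{21})\in L_0$, and write $\mathbb Q_S:=\mathbb R\times\mathbb Q_p$.

**Lemma 3.** *Let $\Lambda\in C_c^\infty(J(\mathbb Q_S)\times\mathbb Q_S^\times\times\mathbb Q_S)$. There is a vector $\phi\in\Pi$, spherical outside $S$, with the following properties.*

*(a) $\mathcal W_\phi(n(x)r(u,c))=\Lambda(x,u,c)$.*

*(b) $\mathcal W_\phi(y)=0$ if $y\in Q(\mathbb A)$ and $\chi_0^y$ is trivial on the root group of $E_{23}$ at some $v\in S$.*

*(c) The constant term of $\Theta_\phi$ along $Z$ vanishes on $Q(\mathbb A)$.*

*Proof.* The restriction of $\chi_0^{n(x)r(u,c)}$ to $A$ has frequencies $uc$, $u$, $x$ on $E_{13}$, $E_{23}$, $e_3^*\otimes J$. Thus $(x,u,c)$ are coordinates on the open set $\mathcal X$ of characters of $A(\mathbb Q_S)$ that are nontrivial on $E_{23}$ at both places.

Let $\rho$ be the Schwartz function on $A(\mathbb Q_S)$ whose Fourier transform is a given $\hat\rho\in C_c^\infty(\mathcal X)$. For $\phi'\in\Pi$ put $\phi:=\int\rho(a)\,a\phi'\,da$. Since $Q$ normalizes $A$, we have
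$$\mathcal W_\phi(y)=\hat\rho(\chi_0^y)\,\mathcal W_{\phi'}(y)\qquad(y\in Q(\mathbb A)).$$
This gives (b). Property (c) holds because $Q$ normalizes $Z$ and $\hat\rho$ vanishes on the characters trivial on $Z$.

Near any point of $\mathcal X$, the function $\mathcal W_{\phi'}(n(x)r(u,c))$ is nonzero for a suitable $\phi'$ spherical outside $S$, as we see by translation. If $\Lambda$ is supported in such a neighborhood, take $\hat\rho=\Lambda/\mathcal W_{\phi'}$. A partition of unity gives the general case. ∎

Fix $\beta_\infty\in C_c^\infty(\mathbb R^\times\times\mathbb R^\times\times\mathbb R)$ with $\beta_\infty(1,1,0)=1$. Define
$$\Lambda_\infty(x,u,c):=|\det x|^{-2}f_\infty(x)\,\beta_\infty(\det x/u,u,c),\qquad\Lambda_p(x,u,c):=\sigma(x)1_{\mathbb Z_p^\times}(u)1_{\mathbb Z_p}(c),$$
where $\Lambda_\infty=0$ if $\det x=0$. Both functions are smooth and compactly supported. From now on $\phi$ is a vector given by Lemma 3 for $\Lambda=\Lambda_\infty\Lambda_p$. It does not depend on $N$. Set
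$$\theta(\Psi)(y):=\int_{[G]}\Psi(g)\,\Theta_\phi(gy)\,dg\qquad(y\in[G_2]).$$

## 4. Reduction of the proof of the main result

### 4.1. The reduction

Write $\theta_i:=\theta(\Psi_i)$, and regard $n(-1/q)$ as an element of $G_2(\mathbb Q_p)$. We will show that
$$V_N(\Psi_1,\Psi_2)=C\int_{[L]}(\theta_1\overline{\theta_2})\big(y\,n(-1/q)\big)\,dy,\tag{4.1}$$
$$\int_{[L]}(\theta_1\overline{\theta_2})\big(y\,n(-1/q)\big)\,dy=\int_{[G_2]}\theta_1\overline{\theta_2}+O(q^{-\delta}).\tag{4.2}$$
The algebraic input (4.1) is proved in §6 and the analytic input (4.2) in §7. Together they give part 1 of Theorem 1 and the formula in part 2. Part 3 is proved in §8.

### 4.2. Inner products of theta lifts

It remains to prove the vanishing in part 2. Let $\Sigma_i$ be the representation generated by $\Psi_i$, with Satake parameters $s_{i,\ell}$. By (M4), $\theta_i$ is a Hecke eigenfunction at each $\ell$. Its Satake parameter in the seven-dimensional representation is $s_{i,\ell}\oplus s_{i,\ell}^{-1}\oplus1$.

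If $\langle\theta_1,\theta_2\rangle\ne0$, these parameters agree for all $\ell$. The classification theorem of [JS] then gives
$$\Sigma_1\boxplus\tilde\Sigma_1\boxplus1=\Sigma_2\boxplus\tilde\Sigma_2\boxplus1.$$
Hence $\Sigma_2$ is $\Sigma_1$ or $\tilde\Sigma_1$, and multiplicity one finishes the argument.

## 5. Further remarks

**5.1.** We do not obtain a closed formula for $V_\infty(\Psi,\Psi)$. The Lapid–Mao conjecture for $G_2$ suggests that $V_\infty(\Psi,\Psi)/\|\Psi\|^2$ is $|L(1,\Psi)|^2$ times local factors at $p$ and $\infty$. Ge [Ge] has recently proved a form of that conjecture under a temperedness hypothesis. We have not carried out the local computations needed to apply it, and nothing here depends on it.

**5.2.** The congruence $p\equiv2\pmod3$ is used through the bijectivity of cubing on $\mathbb Z_p^\times$. We do not treat other primes or the eigenvalue aspect, and we do not remove the weights $\iota_\pi$.

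## 6. Proof of the algebraic input

Put $\phi_N:=n(-1/q)\phi$. This vector still satisfies (b) and (c) of Lemma 3, because $n(-1/q)$ lies in $Q$ and commutes with $Z$.

For $y=\operatorname{diag}(y_0,\det y_0^{-1})\in L_0$ and an invertible scalar $m$, define
$$w(m,y):=\det(y_0)\operatorname{diag}(m,1)\,y_0\in\mathrm{GL}_2.$$
Its determinant is $m\det(y_0)^3$. We first show that $x\mapsto\mathcal W_{\phi_N}(n(x)y)$ is a test function on $G(\mathbb A)$ with a simple spectral transform.

### 6.1. The unramified places

**Lemma 4.** *For $w\in\mathrm{GL}_2(\mathbb Q_\ell)$ there are elements $f_{\ell,w}$ of the spherical Hecke algebra of $G(\mathbb Q_\ell)$ with the following properties.*

*(a) $f_{\ell,w}$ acts on the spherical vector of $\pi_\ell$ by $W_{\pi,\ell}(w)$.*

*(b) $f_{\ell,w}$ is supported on those $x$ with $v_\ell(\det x)\equiv v_\ell(\det w)\pmod3$.*

*(c) For $x\in\mathrm{GL}_3(\mathbb Q_\ell)$ and $y\in L_0(\mathbb Q_\ell)$,*
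$$|\det x|^2\,\mathcal W_\ell(n(x)y)=f_{\ell,w(\det x,y)}(x).$$

*Proof.* We require $f_{\ell,w}$ to transform in $w$ by $\psi$ under $U_2$ on the left, and trivially under $\mathrm{GL}_2(\mathbb Z_\ell)$ on the right. It then suffices to define it for $w=\operatorname{diag}(\ell^{j_1+j_2},\ell^{j_2})$. Put $\lambda:=(j_1+j_2,j_2,0)$. For integers $\nu_1\ge\nu_2\ge\nu_3$ with the same sum as $\lambda$, put
$$k(\nu):=\min(j_1,\ j_2,\ \nu_3,\ \lambda_1-\nu_1).$$
Define
$$f_{\ell,w}:=\ell^{-2(j_1+j_2)}\sum_{\nu:\,k(\nu)\ge0}(1+\ell+\dots+\ell^{k(\nu)})\,1_{K_\ell\ell^\nu K_\ell}.$$
This is zero unless $\lambda$ is dominant, and it satisfies (b).

For dominant $\lambda$, the condition $k(\nu)\ge0$ means that $\nu\le\lambda$ in the dominance order. Kostant's partition function for $A_2$ gives the Kostka–Foulkes polynomial
$$K_{\lambda\nu}(X)=X^{e}+X^{e-1}+\dots+X^{e-k(\nu)},\qquad e=(\lambda_1-\nu_1)+\nu_3.$$
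The Lusztig–Kato formula [Ka] says that $\sum_{\nu\le\lambda}\ell^{e}K_{\lambda\nu}(\ell^{-1})1_{K_\ell\ell^\nu K_\ell}$ has Satake transform $\ell^{j_1+j_2}s_\lambda$, where $s_\lambda$ is the Schur function. So $f_{\ell,w}$ acts by $\ell^{-(j_1+j_2)}s_\lambda$. This equals $W_{\pi,\ell}(w)$ by Shintani's formula [Sh], which proves (a).

Both sides of (c) are right-invariant in $y$ under $L_0(\mathbb Z_\ell)$. Both are multiplied by $\psi(b\det x)$ when $y$ is multiplied on the left by $1+bE_{12}$. We may thus take $y=t$ diagonal. Then $w=t_3^{-1}\operatorname{diag}(t_1\det x,t_2)$, so
$$j_1=v_\ell(t_1\det x/t_2),\qquad j_2=v_\ell(t_2/t_3).$$
Let $\nu$ list the valuations of the elementary divisors of $x/t_3$. Their sum is $j_1+2j_2$. The four entries of (2.3) have least valuations
$$j_2,\qquad\nu_3,\qquad\nu_2+\nu_3-j_2=\lambda_1-\nu_1,\qquad j_1.$$
Also $|\det x|^2|\omega(t)|^2=\ell^{-2(j_1+j_2)}$. Now (c) follows from (M3). ∎

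### 6.2. The places in $S$

Let $\beta_p(w_1,w_2,c)$ be the characteristic function of the set
$$w_2\in\mathbb Z_p^\times,\qquad q^3w_1/w_2^2\in1+q\mathbb Z_p,\qquad c\in\mathbb Z_p.$$
For $v\in S$, define $W_v$ on $\mathrm{GL}_2(\mathbb Q_v)$ to vanish off the open cell and to satisfy
$$W_v\left(\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}w_1&0\\0&w_2\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}\right)=\psi_v(b)\,\beta_v(w_1,w_2,c).$$
The invariant measure on the open cell of $U_2\backslash\mathrm{GL}_2$ is a multiple of $|w_1/w_2|^{-1}d^\times w_1\,d^\times w_2\,dc$. On the support of $\beta_p$ we have $|w_1/w_2|_p=q^3$, and $w_1$ is confined to a coset of $1+q\mathbb Z_p$. Therefore, with $W_S:=W_\infty W_p$,
$$\int_{U_2\backslash\mathrm{GL}_2(\mathbb Q_S)}|W_S|^2=C_1q^{-4}.\tag{6.1}$$

For $w\in\mathrm{GL}_2(\mathbb A)$, define a test function on $G(\mathbb A)$ by
$$f_w:=\kappa^{-1}q^{-2}\,W_S(w)\cdot f_\infty\otimes f_N\otimes\bigotimes_\ell f_{\ell,w_\ell}.$$

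**Proposition 5.** *For $x\in\mathrm{GL}_3(\mathbb A)$ and $y\in L_0(\mathbb A)$,*
$$|\det x|^2\,\mathcal W_{\phi_N}(n(x)y)=f_{w(\det x,y)}(x).$$
*Moreover $\mathcal W_{\phi_N}(n(x)y)=0$ if $x\in J(\mathbb A)$ is singular at the real place.*

*Proof.* By Lemma 4 we need only consider the places in $S$. If the $(2,2)$ entry of $y$ vanishes at one of them, both sides vanish, by Lemma 3(b). Otherwise write $y=(1+bE_{12})\alpha(z)r(u,c)$.

The first factor multiplies both sides by $\psi(b\det x)$. Both sides are unchanged under $(x,y)\mapsto(zx,\alpha(z)y)$. For the left side this follows from (2.4) and $n(zx)\alpha(z)=\alpha(z)n(x)$. For the right side it holds because $w$ is unchanged. So we may assume that $y=r(u,c)$, in which case
$$w=\operatorname{diag}(\det x/u,\,u)\begin{pmatrix}1&0\\c&1\end{pmatrix}.$$

At the real place, both assertions now follow from the definition of $\Lambda_\infty$. At $p$ we have $n(x)r(u,c)n(-1/q)=n(x-u/q)r(u,c)$. We must therefore check, for $u\in\mathbb Z_p^\times$ and $c\in\mathbb Z_p$, that
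$$|\det x|_p^2\,\sigma(x-u/q)=\kappa^{-1}q^{-2}f_N(x)\,\beta_p(\det x/u,u,c).$$

Suppose that $x=(u/q)(1+qx')$ with $x'\in M_3(\mathbb Z_p)$. Then $|\det x|_p=q^3$, and both sides equal $q^6\sigma(x')$. The left side is supported on such $x$.

If the right side is nonzero, then $x=z(1+qx')$ with $x'$ integral and $(qz/u)^3\in1+q\mathbb Z_p$. Since $p\equiv2\pmod3$, this forces $qz/u\in1+q\mathbb Z_p$. So $x$ again has the stated form. ∎

### 6.3. The pretrace formula

Let $F_i(y):=\theta_i(y\,n(-1/q))$, regarded as a function on $[L]$. For $m\in\mathbb Q$, let $F_{i,m}$ be its Fourier coefficient along the upper unipotent subgroup of $L$ with frequencies $(m,1)$ on $(E_{12},E_{23})$. By (2.3), (2.4) and (2.5),
$$F_{i,m}(y)=\int_{[G]}\Psi_i(g)\sum_{\substack{x\in J(\mathbb Q)\\\det x=m}}\mathcal W_{\phi_N}\big(n(g^{-1}xg)y\big)\,dg.$$

Let $y\in L_0(\mathbb A)$. By Proposition 5, $F_{i,0}(y)=0$. For $m\neq0$, put $w:=w(m,y)$. By the product formula, the inner sum is $\sum_{\det x=m}f_w(g^{-1}xg)$.

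Suppose that $\gamma\in\mathrm{GL}_3(\mathbb Q)$ and $f_w(g^{-1}\gamma g)\ne0$. Then $\det\gamma/m$ has valuation divisible by $3$ at every prime. At $\ell$ this is Lemma 4(b), and at $p$ it follows from the supports of $f_N$ and $W_p$. So $\det\gamma/m$ is a rational cube, and exactly one rational multiple of $\gamma$ has determinant $m$. The inner sum therefore equals
$$\sum_{\gamma\in G(\mathbb Q)}f_w(g^{-1}\gamma g).$$

Since $f_N$ acts nontrivially only on supercuspidal representations, the spectral expansion of this kernel involves only cusp forms. Using §2.2 and Lemma 4(a), we obtain $F_{i,m}(y)=\mathbb W_i(w(m,y))$, where
$$\mathbb W_i(w):=\kappa^{-1}q^{-2}d_N\,W_S(w)\sum_{\pi\in\mathcal F_N}h(\pi)\,\mu_\pi(\Psi_i)\prod_\ell W_{\pi,\ell}(w_\ell).\tag{6.2}$$

### 6.4. Parseval

Throughout this subsection $N$ is fixed. For $z\in\mathbb R_{>0}\times\mathbb Z_p^\times$, put $t(z):=\operatorname{diag}(z,1,z^{-1})$ and
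$$I(z):=\int_{[\mathrm{SL}_2\ltimes Z]}(F_1\overline{F_2})(y\,t(z))\,dy,$$
where $\mathrm{SL}_2\subset L_0$. The function $I$ is bounded. As $z_\infty\to0$, the translates of the closed horospheres $[Z]y$ expand and equidistribute in $[L]$ (see [EM]). By bounded convergence,
$$I(z)\longrightarrow\int_{[L]}F_1\overline{F_2}.\tag{6.3}$$

Apply Parseval's identity on $[Z]$. The constant term vanishes by Lemma 3(c). The group $\mathrm{SL}_2(\mathbb Q)$ permutes the other characters transitively, with stabilizer $U_2(\mathbb Q)$. Unfolding and applying Parseval on $[U_2]$ gives
$$I(z)=\int_{U_2(\mathbb A)\backslash\mathrm{SL}_2(\mathbb A)}\sum_{m\in\mathbb Q^\times}(\mathbb W_1\overline{\mathbb W_2})\big(w(m,y\,t(z))\big)\,dy.$$

The argument of $\mathbb W_i$ has determinant $mz^3$. The map $(m,z)\mapsto mz^3$ is a bijection from $\mathbb Q^\times\times\mathbb R_{>0}\times\mathbb Z_p^\times$ onto $\mathbb A^\times/\prod_\ell\mathbb Z_\ell^\times$, and $\mathbb W_i$ is right-invariant under each $\mathrm{GL}_2(\mathbb Z_\ell)$. Hence, for $s>0$,
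$$\int I(z)\,z_\infty^{3s}\,d^\times z=C_2\int_{U_2\backslash\mathrm{GL}_2(\mathbb A)}\mathbb W_1\overline{\mathbb W_2}\,|\det|^s.$$
The function $|\det|$ is bounded on the support of $\mathbb W_i$, so $I(z)=0$ for large $z_\infty$. Multiplying by $s$ and using (6.3), we get
$$\int_{[L]}F_1\overline{F_2}=C_3\lim_{s\to0}\,s\int_{U_2\backslash\mathrm{GL}_2(\mathbb A)}\mathbb W_1\overline{\mathbb W_2}\,|\det|^s.$$

Now insert (6.2) and apply (2.1) to each pair $\pi,\pi'$. By Cauchy–Schwarz and (2.2), the term indexed by $\pi,\pi'$, including the factor $s$, is
$$\ll|h(\pi)h(\pi')|\,(\mathfrak c(\pi)\mathfrak c(\pi'))^{O(1)}$$
uniformly for $0<s\le1$. This is summable, so we may pass to the limit term by term. Only $\pi=\pi'$ survives, and (6.1) gives
$$\int_{[L]}F_1\overline{F_2}=C_4\,q^{-4}d_N^2\,q^{-4}\sum_{\pi\in\mathcal F_N}\iota_\pi|h(\pi)|^2\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}.$$
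Since $d_N$ is a constant multiple of $q^3$, the right side is a constant multiple of $V_N(\Psi_1,\Psi_2)$. This proves (4.1).

## 7. Proof of the analytic input

By (M5), the estimate (4.2) is a case of the next proposition. We prove it by the thickening argument of [EM], carried out at the place $p$.

**Proposition 6.** *Let $\Phi$ be a smooth function on $[G_2]$, bounded together with its first derivatives and right-invariant under a compact open subgroup of the finite adelic points. Then*
$$\int_{[L]}\Phi(y\,n(-1/q))\,dy=\int_{[G_2]}\Phi+O_\Phi(q^{-\delta})$$
*for some $\delta>0$.*

*Proof.* We may assume that $\Phi$ has mean zero. Put $a_N:=\operatorname{diag}(q^{-1},q,1)\in L(\mathbb Q_p)$, so that $n(-1/q)=a_N^{-1}n(-1)a_N$. The integral in question is $\int\Phi(ya_N)\,d\mathfrak m(y)$, where $\mathfrak m$ is the probability measure on $[L]n(-1)$. This measure is independent of $N$ and invariant under $L':=n(1)L(\mathbb Q_p)n(-1)$.

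Let $P$ be the parabolic subgroup of those $b\in G_2(\mathbb Q_p)$ for which $a_N^{-1}ba_N$ remains bounded. Abbreviate $e_i\otimes1$ to $e_i$, and likewise for $e_i^*$. The Lie algebra $\mathfrak p$ of $P$ is spanned by the diagonal subalgebra $\mathfrak t$ and
$$E_{12},\quad E_{13},\quad E_{32},\quad e_1,\quad e_3,\quad e_2^*,\quad e_3^*.$$

We claim that $\mathfrak{sl}(V)+\operatorname{Ad}(n(-1))\mathfrak p=\mathfrak g_2$. Write $n(-1)=\exp X$. Up to nonzero scalars, $\operatorname{ad}X$ acts along the strings
$$e_2^*\to\mathfrak t\to e_2,\qquad E_{12}\to e_1\to e_3^*\to E_{23},\qquad E_{32}\to e_3\to e_1^*\to E_{21}.$$
Work modulo $\mathfrak{sl}(V)$. The images of $\mathfrak t,e_2^*,e_3^*,e_1$ span $\langle e_2,e_2^*,e_3^*,e_1\rangle$. Put $Y_j:=(\operatorname{ad}X)^jE_{32}$. The images of $Y_0,Y_1\in\mathfrak p$ are $Y_1+\frac12Y_2$ and $Y_1+Y_2$, and these span $\langle e_3,e_1^*\rangle$. This proves the claim.

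Choose compact open subgroups $L'_1\subset L'$ and $P_1\subset P$ such that $a_N^{-1}P_1a_N$ fixes $\Phi$ for all $N$. By the claim, the product map $L_1'\times P_1\to G_2(\mathbb Q_p)$ is a submersion. The image of the product of the Haar probability measures is thus $\varrho(g)\,dg$ for some $\varrho\in C_c^\infty(G_2(\mathbb Q_p))$. Put
$$\Phi_N(y):=\int\Phi(yga_N)\varrho(g)\,dg.$$
The invariance of $\mathfrak m$ and of $\Phi$ gives $\int\Phi(ya_N)\,d\mathfrak m=\int\Phi_N\,d\mathfrak m$.

The functions $\Phi_N$ are invariant under a compact open subgroup independent of $N$. By strong approximation, they live on a fixed quotient $\Gamma\backslash G_2(\mathbb R)$. They and their first derivatives are bounded uniformly in $N$.

Strong approximation also shows that the mean zero subspace of $L^2([G_2])$ has no $G_2(\mathbb Q_p)$-invariant vector. Since $G_2$ has rank two, the uniform decay of matrix coefficients [Oh] gives $\|\Phi_N\|_2\ll q^{-\delta_0}$ for some $\delta_0>0$.

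At a point $y$ of injectivity radius at least $\varepsilon$, averaging over a ball in this $14$-dimensional quotient yields
$$|\Phi_N(y)|\ll\varepsilon+\varepsilon^{-7}q^{-\delta_0}.$$
By reduction theory for $L$, the remaining points have $\mathfrak m$-measure $O(\varepsilon^{\delta_1})$ for some $\delta_1>0$. Taking $\varepsilon=q^{-\delta_0/8}$ completes the proof. ∎

## 8. Nonvanishing of the limit

We must find $f_\infty$ with $\theta(\Psi)\neq0$. We use the Fourier coefficient attached to the nilpotent cone, which also underlies the genericity of the lift in [GRS2], [GS].

### 8.1. A Fourier coefficient

The restriction of $\chi_0^{n(x)}$ to $U\cap G_2$ is given by $(1,\operatorname{tr}x,\operatorname{tr}x^\#,\det x)$. It agrees with that of $\chi_0$ exactly when $x$ is nilpotent. Evaluate the corresponding Fourier coefficient of $\theta(\Psi)$ at $\alpha(1/s)n(1)\in G_2(\mathbb R)$, for $s>0$. By (2.4), (M3) and the definition of $\Lambda$, it is a positive multiple of
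$$\mathcal J(s):=\int_{\mathrm{SL}_3(\mathbb Z)\backslash\mathrm{SL}_3(\mathbb R)}\Psi(g)\sum_{\substack{x\in M_3(\mathbb Z)\\x^3=0}}\sigma(x)\,f_\infty(1+s\,g^{-1}xg)\,dg.$$

It suffices to show that $\mathcal J(s)\neq0$ for some $s$ when
$$f_\infty(g)=\exp\big(3\pi-\pi\operatorname{tr}(g\,{}^tg)\big),\qquad g\in\mathrm{SL}_3(\mathbb R)=G(\mathbb R).$$
Indeed, the sum over $x$ then has moderate growth in $g$, while $\Psi$ decays rapidly. Dominated convergence allows us to replace this Gaussian by a compactly supported bi-invariant truncation.

### 8.2. Unfolding

A nilpotent $x$ of rank at most one is centralized by a maximal unipotent $\mathbb Q$-subgroup. Such $x$ contribute zero, by cuspidality.

A regular nilpotent $x$ determines a rational flag. We may therefore unfold to a sum over
$$x=m_1E_{12}+m_2E_{23}+m_3E_{13},\qquad m_1,m_2\ge1,\quad m_3\in\mathbb Z,$$
with $g$ taken modulo the integral upper unipotent group.

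Use Iwasawa coordinates, with unipotent entries $x_1,x_2,x_3$ in positions $(1,2),(2,3),(1,3)$ and torus part $\operatorname{diag}(y_1y_2,y_2,1)$. The measure is $dx\,d^\times y/(y_1y_2)^2$, and
$$f_\infty(1+sg^{-1}xg)=\exp\Big(-\pi s^2\Big[\frac{m_1^2}{y_1^2}+\frac{m_2^2}{y_2^2}+\frac{(m_3+m_1x_2-m_2x_1)^2}{y_1^2y_2^2}\Big]\Big).$$

The weight $\sigma(x)$ has period $p$ in $m_3$. It is independent of $m_3$ unless $p$ divides both $m_1$ and $m_2$. Poisson summation in $m_3$ therefore produces frequencies $\eta\in p^{-1}\mathbb Z$ for which $k_1:=|\eta|m_2$ and $k_2:=|\eta|m_1$ are integers.

The integral over $x_1,x_2,x_3$ vanishes for $\eta=0$. For $\eta\ne0$ it is the Fourier–Whittaker coefficient
$$\frac{A(k_1,k_2)}{k_1k_2}\,W(k_1y_1,k_2y_2)$$
of $\Psi$, where $W$ is the spherical Whittaker function and $A(1,1)\neq0$ [Go, Chapter 6]. Replace $y_i$ by $y_i/k_i$ and collect terms according to the positive integer $j:=|\eta|m_1m_2$. Up to a nonzero constant,
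$$\mathcal J(s)=\frac1s\sum_{j\ge1}b(j)\,\mathcal K(js),$$
where $b(j)\ll j^{O(1)}$ and
$$\mathcal K(s):=\int W(y_1,y_2)\exp\Big(-\pi\Big[\frac{s^2}{y_1^2}+\frac{s^2}{y_2^2}+\frac{y_1^2y_2^2}{s^2}\Big]\Big)\frac{d^\times y}{y_1y_2}.$$
The equation $j=1$ forces $m_1=m_2=|\eta|=1$. By Lemma 2,
$$b(1)=2\sigma(E_{12}+E_{23})A(1,1)\ne0.$$

### 8.3. Completion

By the Vinogradov–Takhtajan formula [Go, §6.1], $W$ is a nonzero multiple of
$$y_1^{\kappa_1}y_2^{\kappa_2}\int_0^\infty K_{\kappa_3}\big(2\pi y_1\sqrt{1+u}\big)K_{\kappa_3}\big(2\pi y_2\sqrt{1+1/u}\big)\,u^{\kappa_4}\,d^\times u$$
for certain complex numbers $\kappa_i$. Insert $K_{\kappa_3}(x)=\frac12\int_{\mathbb R} e^{-x\cosh t+\kappa_3t}\,dt$ for both Bessel functions. Then substitute $s=R^{3/2}$, $y_1=Re^{u_1}$, $y_2=Re^{u_2}$ and $u=e^{u_3}$. We find that $\mathcal K(R^{3/2})$ is a nonzero multiple of
$$R^{\kappa_5}\int_{\mathbb R^5}e^{\mathsf l(\mathbf u)}e^{-R\Upsilon(\mathbf u)}\,d\mathbf u.$$
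Here $\kappa_5\in\mathbb C$, $\mathsf l$ is a complex linear form, and
$$\begin{aligned}\Upsilon(\mathbf u)={}&\pi\big(e^{-2u_1}+e^{-2u_2}+e^{2u_1+2u_2}\big)\\&+2\pi e^{u_1}\sqrt{1+e^{u_3}}\cosh u_4+2\pi e^{u_2}\sqrt{1+e^{-u_3}}\cosh u_5.\end{aligned}$$

Each summand of $\Upsilon$ is log-convex. Their sum is proper and has positive definite Hessian, so it has a unique nondegenerate minimum, with value $\Upsilon_0>0$. Laplace's method gives
$$\mathcal K(R^{3/2})\sim c\,R^{\kappa_5-5/2}e^{-R\Upsilon_0}\qquad(R\to\infty)$$
for some $c\ne0$. Replacing $s$ by $js$ replaces $R$ by $j^{2/3}R$. The terms with $j\ge2$ are thus exponentially smaller in total than the term with $j=1$, and $\mathcal J(s)\ne0$ for large $s$. This proves part 3 and completes the proof of Theorem 1. ∎

## References

[BGS] P. Bakić, W. T. Gan, G. Savin, *$\mathrm{SL}_3$ dual pairs*, arXiv:2610.30479.

[BM] F. Brumley, J. Matz, *Quantum ergodicity for compact quotients of $\mathrm{SL}_d(\mathbb R)/\mathrm{SO}(d)$ in the Benjamini–Schramm limit*, J. Inst. Math. Jussieu 22 (2023).

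[Ca] H. Carayol, *Représentations cuspidales du groupe linéaire*, Ann. Sci. École Norm. Sup. 17 (1984).

[CDK] D. Chatzakos, C. Darreye, I. Kaneko, *Mean values and quantum variance for degenerate Eisenstein series of higher rank*, arXiv:2311.14184.

[EM] A. Eskin, C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).

[FP] M. Feingold, A. Peres, *Distribution of matrix elements of chaotic systems*, Phys. Rev. A 34 (1986).

[Ge] Y. Ge, *Whittaker coefficients of cuspidal representations of $G_2$*, arXiv:2612.45344.

[Go] D. Goldfeld, *Automorphic Forms and L-Functions for the Group $\mathrm{GL}(n,\mathbb R)$*, Cambridge University Press, 2006.

[GRS1] D. Ginzburg, S. Rallis, D. Soudry, *On the automorphic theta representation for simply laced groups*, Israel J. Math. 100 (1997).

[GRS2] D. Ginzburg, S. Rallis, D. Soudry, *A tower of theta correspondences for $G_2$*, Duke Math. J. 88 (1997).

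[GS] W. T. Gan, G. Savin, *Real and global lifts from $\mathrm{PGL}_3$ to $G_2$*, Int. Math. Res. Not. (2003).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).

[Ka] S. Kato, *Spherical functions and a $q$-analogue of Kostant's weight multiplicity formula*, Invent. Math. 66 (1982).

[KP] D. Kazhdan, A. Polishchuk, *Minimal representations: spherical vectors and automorphic functionals*, in Algebraic Groups and Arithmetic, Tata Institute, 2004.

[Li] X. Li, *Upper bounds on $L$-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

[LS1] W. Luo, P. Sarnak, *Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\mathbb Z)\backslash\mathbb H^2$*, Publ. Math. IHÉS 81 (1995).

[LS2] W. Luo, P. Sarnak, *Quantum variance for Hecke eigenforms*, Ann. Sci. École Norm. Sup. 37 (2004).

[MS] K. Magaard, G. Savin, *Exceptional $\Theta$-correspondences I*, Compositio Math. 107 (1997).

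[N1] P. D. Nelson, *Quantum variance on quaternion algebras, I*, arXiv preprint, 2016.

[N2] P. D. Nelson, *Quantum variance on quaternion algebras, III*, arXiv:1903.08686.

[Oh] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. 113 (2002).

[Sh] T. Shintani, *On an explicit formula for class-1 "Whittaker functions" on $\mathrm{GL}_n$ over $P$-adic fields*, Proc. Japan Acad. 52 (1976).

[SV] L. Silberman, A. Venkatesh, *Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras*, Contemp. Math. 739 (2019).

[SW] G. Savin, M. Woodbury, *Matching of Hecke operators for exceptional dual pair correspondences*, J. Number Theory 146 (2015).

[SZ] P. Sarnak, P. Zhao, *The quantum variance of the modular surface*, with an appendix by M. Woodbury, Ann. Sci. École Norm. Sup. 52 (2019).

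[Ze] S. Zelditch, *On the rate of quantum ergodicity I*, Comm. Math. Phys. 160 (1994).

[Zh] P. Zhao, *Quantum variance of Maass–Hecke cusp forms*, Comm. Math. Phys. 297 (2010).
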